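\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{R})}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dev}{dev}

\title{Minimal self-joinings of flows on Veech surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the translation flow on a primitive, non-arithmetic Veech surface has minimal self-joinings in almost every direction.
In every $\SL$ orbit closure whose typical member is primitive of genus at least two, almost every vertical flow is simple and prime.
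\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a translation surface of area one and let $\mu$ be its area measure.
Motion at unit speed in a fixed direction defines a flow $\phi$ that preserves $\mu$.
A \define{self-joining} of $\phi$ is a $\phi\times\phi$ invariant measure on $X\times X$ whose two marginals are $\mu$.
We consider only these two-fold joinings.
An ergodic flow is \define{simple} if every ergodic self-joining other than $\mu\times\mu$ is carried by the graph of an element of its centralizer.
It has \define{minimal self-joinings} if that element is always some $\phi_t$, and it is \define{prime} if it has no proper, non-trivial factors.
A translation flow with minimal self-joinings is prime and not rigid, hence mild mixing.

Translation flows are never mixing~\cite{Kat} and are uniquely ergodic in almost every direction~\cite{KMS}.
One calls $X$ a \define{Veech surface} if the derivatives of its affine automorphisms form a lattice in $\SL$, and \define{arithmetic} if in addition it covers a torus.
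A surface is \define{primitive} if it is not a translation cover of a surface of smaller genus.
Every non-arithmetic Veech surface covers a unique primitive one~\cite{Mol}.
Avila and Delecroix~\cite{AD} proved that on non-arithmetic Veech surfaces the flow is weak mixing in almost every direction.
We determine all of its self-joinings.

\begin{theorem}
\label{thm:veech}
On a primitive, non-arithmetic Veech surface the flow has minimal self-joinings in almost every direction.
On any non-arithmetic Veech surface, in almost every direction, each ergodic self-joining other than $\mu\times\mu$ projects to the graph of some $\phi_t$ on the primitive quotient.
\end{theorem}

The first statement applies to the double pentagon and to the regular octagon with opposite sides glued.
The second applies to the billiard in the regular $n$-gon for every $n\notin\{3,4,6\}$, by~\cite{V89}.
Most of the proof does not need a closed orbit, and it gives the following.

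\begin{theorem}
\label{thm:general}
Let $\M$ be an $\SL$ orbit closure of surfaces of genus at least two, with affine probability measure $m$.
Suppose $m$ almost every surface is primitive.
Then for $m$ almost every surface the vertical flow is simple and prime, and its centralizer is the weak closure of $\{\phi_t\}$.
\end{theorem}

Both theorems concern flows, and we make no claim about their first return maps.
We also do not decide for which $\M$ of larger dimension the centralizer exceeds the flow.

Veech~\cite{V82} asked whether typical interval exchange transformations are simple, and Chaika and Eskin~\cite{CE} showed that on three intervals they are not.
Ferenczi, Holton and Zamboni~\cite{FHZ} proved that linearly recurrent exchanges of three intervals have minimal self-joinings.
Robertson~\cite{Rob} proved mild mixing for linearly recurrent exchanges of type W, and Fr\k{a}czek~\cite{Fra} proved that mild mixing vertical flows are dense in higher genus strata.
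Linear recurrence holds only on a null set of parameters.
Moreover, mild mixing does not imply minimal self-joinings, even in rank one~\cite{CR}.
We know of no earlier example of a translation surface with minimal self-joinings in a set of directions of positive measure.
Ferenczi and Hubert~\cite{FH} showed that square-tiled surfaces are rigid in almost every direction, constructed uncountably many rigid directions for billiards in Veech triangles, and asked whether a typical direction on a primitive Veech surface is rigid.
Theorem~\ref{thm:veech} implies that it is not.

We show that two points coupled by a non-product joining are close at most times along the Teichm\"uller geodesic.
Section~\ref{sec:facts} collects the results we quote.
Section~\ref{sec:companions} shows that points joined by a path with zero holonomy behave independently.
Section~\ref{sec:holes} contains a packing estimate that turns this into closeness, and Section~\ref{sec:commutators} treats the cusps of a Veech surface.
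The theorems are proved in Section~\ref{sec:proof}.

Several ideas are borrowed.
The map $J$ of Section~\ref{sec:holes} is a version of the shadowing map of Franks and Fathi~\cite{Fat} and of Bufetov's finitely additive measures~\cite{Buf}.
Bounding the fibres of a joining by almost orthogonality is in the spirit of King~\cite{Kin}.
Comparing orbits on the two sides of a singularity is the mechanism of~\cite{Rob}, and cusp excursions play a related role in~\cite{AD}.

\section{Orbit closures}
\label{sec:facts}

Fix $\M$ and $m$ as in Theorem~\ref{thm:general}; see~\cite{EMi,EMM}.
Write $g$ for the genus, $\Sigma$ for the set of cone points, and $\ell$ for the length of the shortest saddle connection.
From now on $\phi$ is the vertical flow and $h$ the horizontal flow.
Put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}
\qquad
U_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.
\]
We regard $a_tY$ and $U_rY$ as the set $Y$ with new charts.
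Thus $U_rY$ has the same vertical flow as $Y$, and $a_tY$ has the same one up to speed.
The metric $d_t$ of $a_tY$ satisfies $d_t(x,h_ux)\le e^t|u|$ and $d_t(x,\phi_sx)\le e^{-t}|s|$.

We discard the null set of surfaces that are not primitive, do not have dense orbit, have a vertical or horizontal saddle connection, or have non-ergodic vertical flow.
On each surface we ignore the null set of points on singular vertical or horizontal leaves.

Fix a compact $\K\subset\M$ with $m(\K)>0.99$.
Integer times $n$ are called \define{levels}, and $n$ is \define{thick} if $a_nY\in\K$.
The flow $a_t$ is mixing on $\M$, so for almost every $Y$ the gap between thick levels near $n$ is $o(|n|)$.
Put $I=[-\frac12,\frac12]$ and $\K'=U_I\K$.
Invariance of $m$ gives, for $F\ge0$,
\begin{equation}
\label{eqn:average}
\int_\K F\,dm\le\int_{\K'}\int_I F(U_rZ)\,dr\,dm(Z).
\end{equation}

Let $\M^k$ be the space of surfaces of $\M$ with $k$ distinct regular marked points.
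A covering from a primitive surface to a half-translation surface is an isomorphism or the quotient by an involution with derivative $-\mathrm{Id}$, and there is at most one such involution.
Call $z_1,\dots,z_k$ \define{free} if they are distinct regular points, no two are exchanged by that involution, and none is a periodic point in the sense of~\cite{AW}.
By \cite[Theorems~1.2 and~1.3]{AW} there are finitely many periodic points, and a free tuple has dense orbit in $\M^k$.
So \cite[Theorem~2.10]{EMM} gives the following.

\begin{theorem}
\label{thm:emm}
If $z_1,\dots,z_k\in Z$ are free and $F$ is bounded and continuous on $\M^k$ then
\[
\frac1T\int_0^T\!\int_I F\big(a_{-t}U_r(Z,z_1,\dots,z_k)\big)\,dr\,dt\to\iint F\,d\mu^k\,dm.
\]
\end{theorem}

For functions on surfaces, marked or not, put $PW(Z)=\frac12\int_{-1}^1W(a_{-\tau}U_rZ)\,dr$.
We use the function of Eskin and Masur~\cite{EMa}; see \cite[Lemma~2.10]{Ath}.
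It is a locally bounded function $W_0\ge\ell^{-1/2}$ such that, for each $\epsilon>0$ and all large $\tau$,
\begin{equation}
\label{eqn:margulis}
PW_0\le\epsilon W_0+b
\end{equation}
for some $b$.
(The cited estimate is for circle averages. It transfers to $P$ because $W_0$ changes by a bounded factor under bounded elements of $\SL$.)

Let $\Lambda\subset\mathbb{R}^2$ be the group of holonomies of closed curves on $Y$.
Its rank exceeds two because $Y$ does not cover a torus.
Put $V=\Lambda\otimes\mathbb{R}$ and let $\hol:V\to\mathbb{R}^2$ extend the inclusion.
By Wright~\cite{Wri}, $\M$ is defined in period coordinates by linear equations over a number field, and for almost every $Y$ the space $V$ is dual to the sum of the Galois conjugates of the absolute part of the tangent space to $\M$.
By Filip~\cite[Corollary~1.7]{Fil} these bundles are symplectic with no zero Lyapunov exponents.
Write $\|\cdot\|_n$ for the Hodge norm on $V$ at $a_nY$; it changes by at most a factor $e$ per level.
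Oseledets' theorem gives
\[
V=E^v\oplus E^h,\qquad \dim E^v=\dim E^h\ge2,
\]
where $E^v$ is contracted as $n\to+\infty$ and $E^h$ as $n\to-\infty$.

Finally, there is $D\ge1$ such that for all $R\ge2$
\begin{equation}
\label{eqn:diophantine}
m\{Z\in\K:0<|\hol\gamma|<R^{-D}\textrm{ for a closed curve $\gamma$ of length}\le2R\}\le C/R.
\end{equation}
Indeed, in each of finitely many period charts there are $O(R^{2g})$ such homology classes.
By Liouville's inequality each defines a linear functional on $\M$ that vanishes or has norm at least $R^{-O(1)}$, and $m$ is given by Lebesgue measure in the chart.

\section{Companions}
\label{sec:companions}

Say that $y'$ is an \define{$R$-companion} of $y$ in $Z$ if $y'\ne y$ and some path from $y$ to $y'$ has length at most $R$ and zero holonomy.
Let $\hat Z$ be the cover of $Z$ with deck group $\Lambda$, on which the developing map $\dev$ is defined.
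For $Z\in\K'$ a ball of radius $R\ge1$ in $\hat Z$ meets $O(R^{2g})$ triangles of a lifted triangulation, and $\dev$ is injective on each.
So a point has $O(R^{2g})$ $R$-companions.
Note also that if $Z\in\K$ and a path from $y$ to $y'\neq y$ has the same holonomy as some closed curve, both of length at most $R$, then $y'$ is a $(2R+C)$-companion of $y$.

\begin{proposition}
\label{prop:separate}
There are $\delta_0>0$ and $0<\beta<\frac1{10}$ such that the following holds for almost every $Y$ and every large thick level $n$.
There is $B_n\subset Y$ with $\mu(B_n)\le e^{-\beta n}$ such that, if $y\notin B_n$ and $y'$ is an $e^{\beta n}$-companion of $y$ in $a_nY$, then $d_j(y,y')>\delta_0$ for more than half of the levels $1\le j\le n$.
\end{proposition}
\begin{proof}
Let $\rho$ be the distance between two marked points.
We claim that
\[
P\rho^{-1/2}\le Ce^{-\tau/2}\rho^{-1/2}+b_\tau\ell^{-1/2}.
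\]
This is clear if $\rho\ge e^{-2\tau}\ell/100$.
Otherwise the shortest path between the points consists of at most two segments.
It is still the shortest after applying $a_{-\tau}U_r$, because a shorter path would be homotopic to it and geodesics are preserved by $\SL$.
The claim then follows from $\int_{-1}^1|a_{-\tau}U_rv|^{-1/2}dr\le Ce^{-\tau/2}|v|^{-1/2}$.

Take $\tau$ to be a large integer.
By \eqref{eqn:margulis}, a function $W=\rho^{-1/2}+B W_0+B'$ with suitable constants satisfies $PW\le1.01W$ everywhere and $PW\le0.02W$ wherever $W$ exceeds some threshold.
Let $Z_0\in\K'$ carry two marked points and put $Z_{i+1}=a_{-\tau}U_{r_i}Z_i$, with the $r_i$ independent and uniform on $[-1,1]$.
Let $H_k$ count the $i<k$ for which $W(Z_i)$ exceeds the threshold.
Then $W(Z_k)1.01^{-k}0.02^{-H_k}$ is a supermartingale, so $H_k\ge k/3$ has probability at most $Ce^{-k}\rho(Z_0)^{-1/2}$.

The variable $r=\sum e^{-2i\tau}r_i$ has density $\frac12$ on $I$, and $Z_i$ differs from $a_{-i\tau}U_rZ_0$ by a bounded element of $\SL$.
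Hence there are $\delta_0,\alpha>0$ such that the set of $r\in I$ for which $\rho(a_{-i}U_rZ_0)\le\delta_0$ for at least half of $0\le i<n$ has measure at most $Ce^{-\alpha n}\rho(Z_0)^{-1/2}$.

Put $R=e^{\beta n}$ and $Z=a_nY$.
Let $B_n'$ be the set of $y$ having an $R$-companion in $Z$, at distance at least $R^{-D}$, that violates the conclusion.
By \eqref{eqn:average} and the count of companions,
\[
\int_\K\mu(B_n')\,dm(Z)\le CR^{2g+D/2}e^{-\alpha n}\le Ce^{-2\beta n}
\]
if $\beta$ is small.
By Borel--Cantelli, for almost every $Y$ and all large thick $n$ we have $\mu(B_n')\le\frac12e^{-\beta n}$ and $Z$ lies outside the set in \eqref{eqn:diophantine}.
A point with an $R$-companion at distance less than $R^{-D}$ is then within $R^{-D}$ of $\Sigma$, since otherwise the segment joining them would have non-zero holonomy.
Add these points to $B_n'$ to get $B_n$.
\end{proof}

Fix $0<\eta<\min\{1,\delta_0/12\}$ so small that, on every $Z\in\K$, we have $\ell>100\eta$ and the $10\eta$-neighbourhood of $\Sigma$ has area less than $\frac1{20}$.
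Let $\E_n(\delta)$ be the set of pairs $(x,y)$ with $d_j(x,y)\le\delta$ for at least three quarters of the levels $1\le j\le n$.

\begin{corollary}
\label{cor:unique}
For almost every $Y$ and every large thick $n$ the following holds.
Let $(x,y)$ and $(h_vx,y')$ belong to $\E_n(\delta_0/3)$, with $y\notin B_n$ and $|u|,|v|\le\eta e^{-n}$.
Suppose that a path from $y$ to $h_uy'$ has the same holonomy as some closed curve, and that both have $d_n$-length at most $\frac14e^{\beta n}$.
Then $y=h_uy'$.
\end{corollary}
\begin{proof}
Otherwise $h_uy'$ is an $e^{\beta n}$-companion of $y$.
But $d_j(y,h_uy')\le\frac23\delta_0+2\eta\le\delta_0$ for at least half of the levels.
\end{proof}

Fix a countable family $\mathcal{F}$ of continuous functions $f:\M^1\to[-1,1]$ with zero integral on each surface, whose restrictions to almost every surface span a dense subspace of the mean zero functions in $\mathrm{L}^2(\mu)$.
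Given $f\in\mathcal F$, $Y$ and a real $t$, put
\[
c_t(y,y')=\frac1{\eta e^t}\int_0^{\eta e^t}f(Y,\phi_sy)f(Y,\phi_sy')\,ds.
\]

\begin{proposition}
\label{prop:decorrelate}
There are real times $t_k\to\infty$ such that, for almost every $Y$, every $f\in\mathcal F$ and every $R$,
\[
1_\K(a_{t_k}Y)\int\sum_{y'}c_{t_k}(y,y')^2\,d\mu(y)\to0,
\]
where $y'$ ranges over the $R$-companions of $y$ in $a_{t_k}Y$.
\end{proposition}
\begin{proof}
Let $\Theta(t)$ be the integral over $Y$ of this quantity at time $t$.
Substitute $Z=a_tY$ and apply \eqref{eqn:average}.
Since $U_r$ does not change the vertical flow $\phi$ of $Z$, this bounds $\Theta(t)$ by the integral over $Z\in\K'$ and $y$, summed over the $2R$-companions $y'$, of
\[
\frac1{\eta^2}\int_0^\eta\!\int_0^\eta\!\int_If^{\otimes4}\big(a_{-t}U_r(Z,\phi_sy,\phi_sy',\phi_{s'}y,\phi_{s'}y')\big)\,dr\,ds\,ds'.
\]
The four points are free for almost every $(s,s')$, and $f^{\otimes4}$ has integral zero.
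Theorem~\ref{thm:emm} and dominated convergence give $\frac1T\int_0^T\Theta\to0$.
By a diagonal argument there are $t_k\to\infty$ with $\sum\Theta(t_k)<\infty$ for every $f\in\mathcal F$ and every integer $R$.
\end{proof}

\section{Holes}
\label{sec:holes}

Write $\pi^v$ and $\pi^h$ for the projections of $V=E^v\oplus E^h$.

\begin{lemma}
\label{lem:J}
For almost every $Y$ there is a continuous map $J:\hat Y\to V$ such that
\begin{enumerate}
\item $J(\gamma\hat x)=J(\hat x)+\gamma$ for all $\gamma\in\Lambda$;
\item $\pi^vJ$ is constant on horizontal segments and $\pi^hJ$ is constant on vertical segments;
\item $\hol\circ J-\dev$ is constant.
\end{enumerate}
It is unique up to a constant, and the same map serves for every $a_tY$.
\end{lemma}
\begin{proof}
At each thick level $n$ choose a map $J_n$ satisfying (1) that vanishes at a base point and is $C$-Lipschitz from $d_n$ to $\|\cdot\|_n$.
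This is possible by compactness of $\K$.
If $n,n'$ are consecutive thick levels then $J_n-J_{n'}$ descends to $Y$, so $\|J_n-J_{n'}\|_n\le e^{o(|n|)}$.
By Oseledets' theorem there is $\lambda>0$ with $\|\pi^vw\|_0\le e^{-\lambda|n|}\|w\|_n$ for $n$ near $-\infty$, and $\|\pi^hw\|_0\le e^{-\lambda n}\|w\|_n$ for $n$ near $+\infty$.
Hence
\[
J=\lim_{n\to-\infty}\pi^vJ_n+\lim_{n\to+\infty}\pi^hJ_n
\]
exists locally uniformly, depends measurably on $Y$, and satisfies (1).
It satisfies (2) because horizontal segments shrink as $n\to-\infty$ and vertical ones as $n\to+\infty$.

A continuous function on $Y$ that is constant along a minimal foliation is constant.
This gives uniqueness.
It also gives (3), because the vertical part of $\hol$ vanishes on $E^h$ and the horizontal part vanishes on $E^v$.
\end{proof}

Let $\bar J:Y\to V/\Lambda$ be the induced map.

\begin{lemma}
\label{lem:torsion}
For almost every $Y$:
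\begin{enumerate}
\item only finitely many translations of $V/\Lambda$ preserve $\bar J(Y)$;
\item for almost every $y$ there is no $y'\ne y$ with $\bar J(y')-\bar J(y)$ of finite order.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) These translations form a closed subgroup.
If it is infinite then $J(\hat Y)$ contains a line.
By Baire's theorem the image of some closed rectangle contains a segment.
Suppose that its direction has non-zero $E^v$ component; the other case is symmetric.
On the rectangle $\pi^vJ$ is a function of height alone, and it is injective by Lemma~\ref{lem:J}(3).
So $\pi^vJ$ maps some vertical segment $\sigma$ into a line.
As $\dim E^v\ge2$, there is a functional $\xi\ne0$ on $E^v$ with $\xi\pi^vJ$ constant on $\sigma$.

Apart from finitely many points, every vertical segment of $Y$ is a finite union of pieces that the horizontal flow carries into the image of $\sigma$.
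So $\xi\pi^vJ$ is constant on all vertical and horizontal segments, hence on $\hat Y$.
Then $\xi\pi^v$ vanishes on $\Lambda$, which is impossible because $\Lambda$ spans $V$.

(2) Fix $q\in\mathbb{N}$.
By Lusin's theorem $J$ depends continuously on $Y$ in a compact set $\mathcal{L}$ with $m(\mathcal L)>\frac12$.
The set
\[
Q=\{(Y,y,y')\in\M^2:Y\in\mathcal L,\ q\bar J(y)=q\bar J(y')\}
\]
is closed.
It is null, because the fibres of $q\bar J$ are countable by Lemma~\ref{lem:J}(3).
For almost every $Z$ and almost every $r\in I$, the orbit $a_{-t}U_rZ$ spends more than half its time in $\mathcal L$.
Let $y,y'\in Z$ be free.
If $q\bar J(y)=q\bar J(y')$ on $U_rZ$ for a positive measure set of $r$, then the averages in Theorem~\ref{thm:emm} give $Q$ a mass bounded away from zero, a contradiction.

The equality $q\bar J(y)=q\bar J(y')$ forces paths from $y$ to $y'$ to have holonomy in $\frac1q\Lambda$.
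This condition does not involve $r$ and leaves countably many $y'\ne y$ for each $y$.
For all but countably many $y$, each of them forms a free pair with $y$.
Fubini's theorem and invariance of $m$ finish the proof.
\end{proof}

For a pair $p=(x,y)$ choose lifts and put $D_p(s)=J(\phi_s\hat y)-J(\phi_s\hat x)$.
The level sets of $D_p$ do not depend on the lifts.
Let $\G(\delta,L)$ be the set of surfaces with the following property: for every pair $p$ at distance more than $\delta$, there is an interval of length $1/L$ in $[-L,L]$ on which $D_p$ never equals $D_p(0)$.
We call such an interval a \define{hole}.

\begin{proposition}
\label{prop:holes}
For every $\delta>0$ we have $m(\G(\delta,L))\to1$ as $L\to\infty$.
\end{proposition}
\begin{proof}
Let $Y$ satisfy Lemma~\ref{lem:torsion} and suppose it lies in no $\G(\delta,L)$.
Taking a limit of counterexamples gives two upward, unit speed vertical lines $x(s),y(s)$ with $x(0)\ne y(0)$ and $\bar J(y(s))-\bar J(x(s))$ equal to a constant $w$.
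The lines may pass through a cone point, but each does so at most once, and all four half-lines are dense.
Thus $\bar J(Y)+w=\bar J(Y)$, and $w$ has finite order.

Let $z$ be a regular point satisfying Lemma~\ref{lem:torsion}(2).
Choose $s_k\to+\infty$ with $x(s_k)\to z$ and $y(s_k)\to z'$.
Then $\bar J(z')-\bar J(z)=w$, so $z'=z$ and $w=0$.
For large $k$, nearby lifts of $x(s_k)$ and $y(s_k)$ have images under $J$ that differ by a small element of $\Lambda\subset V$, hence by zero.
By Lemma~\ref{lem:J}(3), $x(s_k)=y(s_k)$.
The same holds along a sequence tending to $-\infty$.
So the lines separate at a cone point before time $0$ and merge at a cone point afterwards.
This gives a vertical saddle connection.
\end{proof}

A set $A$ of pairs in $Z$ is \define{$K$-sparse up to time $S$} if no orbit segment of $\phi\times\phi$ of length $S$ contains points $(x_0,y_0),\dots,(x_K,y_K)$ of $A$ for which there are $v_i\in[0,\eta]$ with all the points $h_{-v_i}x_i$ equal and all the points $h_{-v_i}y_i$ distinct.
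The next estimate is the heart of the proof.
Its right-hand side does not depend on $n$.

\begin{proposition}
\label{prop:packing}
Let $Z\in\K$ satisfy Lemma~\ref{lem:J}, let $\nu$ be a self-joining of its vertical flow, and let $A$ be $K$-sparse up to time $e^n$.
Then
\[
\sum_{1\le j\le n,\ a_jZ\in\G(\delta,L)}\nu\big(A\cap\{d_j>\delta\}\big)\le C_LK.
\]
\end{proposition}
\begin{proof}
Cover $Z$ by a bounded number of embedded squares of side $\eta$ with horizontal and vertical sides.
Call a horizontal cross-section of a square a floor.
Fix a pair $p=(x,y)$ and a floor, with left endpoint $z$.
Consider the times $s\in[0,e^n]$ at which $(\phi_sx,\phi_sy)\in A$ and $\phi_sx=h_vz$ lies on the floor.
They are $\eta$-separated.
They fall into at most $K$ classes according to the value of $h_{-v}\phi_sy$.

Let $F$ be one class and let $s,s'\in F$.
Then $\phi_{s'}x=h_u\phi_sx$ and $\phi_{s'}y=h_u\phi_sy$ for the same $u$.
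So between these times both orbits close up to loops with the same holonomy $\gamma=(-u,s'-s)$.
By Lemma~\ref{lem:J}, $J$ increases by $\pi^v\gamma$ along both orbits.
Hence $D_p$ is constant on $F$.

For $j$ as in the sum let $F_j$ be the set of $s\in F$ with $d_j(\phi_sx,\phi_sy)>\delta$.
Each $s\in F_j$ has a hole of length $e^j/L$ inside $[s-Le^j,s+Le^j]$.
The hole is disjoint from $F$, so its middle half lies in
\[
\Omega_j=\{r\in\mathbb{R}:e^j/4L\le\operatorname{dist}(r,F)\le Le^j\}.
\]
Any $r$ is within $Le^j$ of at most $3Le^j/\eta$ points of $F$.
Therefore $\#F_j\le6L^2|\Omega_j|/\eta$.
The sets $\Omega_j$ lie in $[-Le^n,(L+1)e^n]$ and overlap at most $1+\log4L^2$ times.
So $\sum_j\#F_j\le C_Le^n$.

Sum over the classes, integrate over the floors of each square, and sum over the squares.
This bounds by $C_LKe^n$ the sum over $j$ of the time in $[0,e^n]$ that the orbit of $p$ spends in $A\cap\{d_j>\delta\}$.
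Now integrate over $p$.
\end{proof}

\section{Commutators}
\label{sec:commutators}

In this section $\M$ is the orbit of a non-arithmetic Veech surface.
We use the following facts, for which see \cite[Section~2]{AD} and~\cite{V89}.
Non-parallel saddle connections span parallelograms of area bounded below.
The direction of a saddle connection decomposes the surface into cylinders with commensurable moduli, and up to affine automorphisms there are finitely many such directions, each fixed by a parabolic automorphism.
Lastly, $\Lambda\otimes\mathbb{Q}$ is a vector space over the trace field, which is larger than $\mathbb{Q}$.

Put
\[
\Delta_Z(u,t)=\mu\{x\in Z:h_u\phi_tx\ne\phi_th_ux\}.
\]
This function is even and subadditive in each variable, and $\Delta_Z(u,t)=\Delta_{a_sZ}(e^su,e^{-s}t)$.

\begin{lemma}
\label{lem:cusp}
There are $T\in\mathbb{N}$ and $\epsilon,c_1>0$ with the following property.
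If $Z\in\M$ has a saddle connection with holonomy $(\theta,1)$, and $t\ge T$ satisfies $|\theta|t\le\epsilon$, then $\Delta_Z(u,t)\ge c_1$ for some $|u|\le1$.
\end{lemma}
\begin{proof}
Shear $Z$ horizontally to get a surface $Z_0$ in which this saddle connection is vertical.
Then $Z_0=U_rZ_1$ with $r$ bounded and $Z_1$ in a fixed finite set.
In the charts of $Z_0$ the flow $\phi$ has velocity $(-\theta,1)$ and $h$ is unchanged.

The horizontal holonomies of closed curves are integer combinations of the widths of the vertical cylinders.
Their rational span is a non-zero vector space over the trace field.
So the widths are not all commensurable, and since the moduli are, the circumferences are not.
Thus there are cylinders $C,C'$, adjacent along a saddle connection $\sigma$, with incommensurable circumferences $c,c'$.

Take $\epsilon$ less than a tenth of $1$ and of every width.
Consider the $x\in C$ at horizontal distance between $2\epsilon$ and $3\epsilon$ from $\sigma$.
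Their area is bounded below.
Let $u=\pm5\epsilon$ carry them across $\sigma$.
For time $t$ the orbit of $x$ stays in $C$, so it is homotopic to $k=\lfloor t/c\rfloor$ turns followed by a path of bounded length.
The same holds for $h_ux$ in $C'$ with $k'=\lfloor t/c'\rfloor$.

If $h_u\phi_tx=\phi_th_ux$ then the two short paths and the two horizontal segments form a closed curve of bounded length with holonomy $(0,k'c'-kc)$.
Since $U_r$ fixes vertical vectors, this leaves finitely many values for $k'c'-kc$.
Each value determines $k$, so $t$ is bounded.
Take $T$ beyond the bound.
\end{proof}

\begin{proposition}
\label{prop:commutator}
There is $c>0$ such that for all $Z\in\K$ and $|t|\ge1$ one has $\Delta_Z(u,t)\ge c$ for some $|u|\le\eta$.
\end{proposition}
\begin{proof}
Assume $t\ge1$.
By subadditivity it suffices to find a bounded $u$, and we may replace $t$ by a bounded integer multiple.
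Choose $0<\delta<1$ so that $\ell\ge2\delta$ on $\K$ and, on any surface of $\M$, saddle connections shorter than $\delta$ are parallel.
Define $s_1>0$ by $e^{-s_1}t=\delta/10$, and fix $M$ with $Te^{-M}\le\epsilon$.

Suppose that $\ell(a_sZ)\ge\delta$ for some $s\in[s_1,s_1+M]$.
On $a_sZ$ consider rectangles of width $\delta/10$ and height $e^{-s}t$.
The two ways around such a rectangle end on different sheets if it encloses a cone point.
So $\Delta_Z(e^{-s}\delta/10,t)\ge e^{-M}\delta^2/100$.

Otherwise, by connectedness, a single saddle connection is shorter than $\delta$ throughout $[s_1,s_1+M]$.
Its holonomy $(v_1,v_2)$ on $Z$ satisfies $|v_1|\le\delta e^{-s_1-M}$ and $\delta\le|v_2|\le\delta e^{s_1}$.
Put $s=\log|v_2|$ and $t'=e^{-s}t$.
On $a_sZ$ the holonomy is $\pm(\theta,1)$, and we have $t'\ge\frac1{10}$ and $|\theta|t'=|v_1|t\le\frac1{10}e^{-M}$.
Lemma~\ref{lem:cusp} applies to $10Tt'$.
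It gives $\Delta_Z(u,10Tt)\ge c_1$ for some $|u|\le e^{-s}\le1/\delta$.
\end{proof}

\section{Proof of main theorems}
\label{sec:proof}

We return to a general $\M$.
The exceptional sets of surfaces below do not depend on the joining.

\begin{proposition}
\label{prop:close}
For almost every $Y$, every ergodic self-joining $\nu\ne\mu\times\mu$ and every $\delta>0$, the levels $j\geq1$ with $d_j(x,y)>\delta$ have density zero for $\nu$ almost every $(x,y)$.
\end{proposition}
\begin{proof}
Fix rationals $0<\delta\le\delta_0/3$ and $0<\kappa<\frac14$.
Choose $L$ so that $\G=\G(\delta,L)$ has measure more than $1-\kappa/4$.
For almost every $Z$ there is $N_0$ such that, for all $n\ge N_0$:
\begin{enumerate}
\item if $n$ is thick then $\mu(B_n)\le e^{-\beta n}$ and Corollary~\ref{cor:unique} holds at $n$;
\item there is a thick level $n'$ between $(1+\beta/4)n$ and $(1+\beta/2)n$;
\item the proportion of levels $j$ with $a_jZ\notin\G$ is at most $\kappa/2$, both in $[1,n]$ and in $(n,n']$.
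\end{enumerate}
Fix a large $N_0$ for which the set $\mathcal P$ of such $Z\in\K$ has positive measure.
Since $a_t$ is mixing, almost every $Y$ has $a_{t_k}Y\in\mathcal P$ for infinitely many $k$, where the $t_k$ come from Proposition~\ref{prop:decorrelate}.
We work with one such surface $Z=a_{t_k}Y$, to be chosen below, and measure levels and time on $Z$.
Let $E_n$ be the set of pairs with $d_j>\delta$ for at most $\kappa n$ of the levels $1\le j\le n$.

We first show that closeness propagates.
Let $n\ge N_0$ be thick and put $A=\{(x,y)\in E_n:y\notin B_n\}$.
On $a_nZ$ this set is $1$-sparse up to time $e^{n'-n}$.
Indeed, given $(x_0,y_0)$ and $(x_1,y_1)$ as in the definition, follow the orbit from $y_0$ to $y_1$ and then move horizontally by $v_0-v_1$.
The same route from $x_0$ is a closed curve, and both have length at most $e^{\beta n/2}+1$.
So Corollary~\ref{cor:unique} gives $y_0=h_{v_0-v_1}y_1$.

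A pair in $E_n\setminus E_{n'}$ has $d_j>\delta$ at no fewer than $\frac\kappa2(n'-n)$ levels $j\in(n,n']$ with $a_jZ\in\G$.
Proposition~\ref{prop:packing} therefore gives
\[
\nu(E_n\setminus E_{n'})\le e^{-\beta n}+\frac{8C_L}{\kappa\beta n}.
\]
Start from a thick $n_0\ge N_0$ and put $n_{i+1}=n_i'$.
The $n_i$ grow geometrically, so
\begin{equation}
\label{eqn:propagate}
\nu\Big(E_{n_0}\setminus\bigcap_iE_{n_i}\Big)\le\frac{C'}{n_0},
\end{equation}
where $C'$ does not depend on $Z\in\mathcal P$.

Next we show that $E_{n_0}$ is large for a suitable choice of $Z$.
As $\nu\ne\mu\times\mu$, there are $f\in\mathcal F$ and a continuous $\psi:Y\to[-1,1]$ with $c=\int\psi(x)f(Y,y)\,d\nu>0$.
Below $f$ means $f(Y,\cdot)$.
Put $K=\lceil16/c^2\rceil$ and fix $N\ge N_0$ with $(C'+2C_LK/\kappa)/N<\frac12$.
Put $R=2e^{2N}+C$.
Let $A$ now be the set of pairs $(x,y)$ such that
\begin{enumerate}
\item $x$ and $y$ are more than $10\eta$ from $\Sigma$ in $Z$;
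\item the average of $\psi(\phi_sx)f(\phi_sy)$ over $0\le s\le\eta$ exceeds $c/2$;
\item $|c_{t_k}(y,y')|\le c^2/32$ for every $R$-companion $y'$ of $y$ in $Z$.
\end{enumerate}
Time $\eta$ on $Z$ is time $\eta e^{t_k}$ on $Y$.
So the ergodic theorem and Proposition~\ref{prop:decorrelate} give $\nu(A)>\frac34$ for large $k$.

We claim that $A$ is $K$-sparse up to time $e^{2N}$ when $k$ is large.
If not, take $(x_i,y_i)$ and $v_i$ as in the definition.
Put $\Psi_i(s)=\psi(\phi_sx_i)$ and $F_i(s)=f(\phi_sy_i)$, and use normalized Lebesgue measure on $[0,\eta]$.
By (1), orbits displaced horizontally by at most $\eta$ from $x_i$ or $y_i$ stay parallel to theirs for this time.
In $Y$ they are at most $e^{-t_k}$ away.
Hence $\Psi_i=\Psi_0+o(1)$ as $k\to\infty$, and $\langle\Psi_0,F_i\rangle\ge c/2-o(1)$.
For $i\ne l$ the point $h_{v_i-v_l}y_l$ is an $R$-companion of $y_i$, so $|\langle F_i,F_l\rangle|\le c^2/32+o(1)$.
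Thus
\[
\frac{c^2}4-o(1)\le\Big\|\frac1{K+1}\sum_{i=0}^KF_i\Big\|^2\le\frac{c^2}{16}+\frac{c^2}{32}+o(1),
\]
which is false for large $k$.

Fix such a $k$ and a thick level $n_0\in[N,2N]$ of $Z$.
Proposition~\ref{prop:packing} gives $\nu(A\setminus E_{n_0})\le2C_LK/(\kappa N)$.
With \eqref{eqn:propagate} this shows that $\bigcap E_{n_i}$ has positive measure.
For pairs in this set, the levels of $Z$ with $d_j>\delta$ have upper density at most $2\kappa$.
Passing to the levels of $Y$ changes distances by at most a factor $e$, and flowing a pair changes $d_j$ by $o(1)$.
By ergodicity, for almost every pair the levels of $Y$ with $d_j>3\delta$ have upper density at most $2\kappa$.
Let $\delta$ and $\kappa$ tend to zero.
\end{proof}

\begin{proposition}
\label{prop:shifts}
Fix $0<\epsilon<\frac1{10}$.
For almost every $Y$ and every ergodic self-joining $\nu\ne\mu\times\mu$ there are $N\in\mathbb{N}$, a set $\mathcal T$ of thick levels with lower density more than $0.9$, and numbers $|s_j|\le\eta e^j$, such that for all $j\in\mathcal T$
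\begin{align}
\label{eqn:graph}
&\nu\{(x,y):y=h_u\phi_{s_j}x\textrm{ for some }|u|\le\eta e^{-j}\}>1-\epsilon,\\
\label{eqn:good}
&\mu\{z:(z,\phi_{s_j}z)\in\E_n(\delta_0/3)\textrm{ for all }N\le n\le j\}>1-\epsilon.
\end{align}
\end{proposition}
\begin{proof}
Let $\G'$ be the set of $Z\in\K$ on which every vertical segment of length $L$ meets every horizontal segment of length $2\eta$.
By minimality we can choose $L$ with $m(\G')>0.99$.
Choose $0<\delta<\eta/10$ so that, on every $Z\in\K$, each of the following sets has area less than $\epsilon/10$:
the points $x$ for which $\phi_{[0,L]}x$ comes within $2\delta$ of $\Sigma$, and the points $z$ for which the rectangle $[-\eta,\eta]\times[-\delta,\delta]$ about $z$ meets $\Sigma$.

Call $j$ \define{regular} for $p=(x,y)$ if $a_jY\in\G'$, $d_j(x,y)\le\delta$, and $\phi_{[0,Le^j]}x$ stays more than $2\delta$ from $\Sigma$ in the metric $d_j$.
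The segment from $x$ to $y$ then has holonomy $(u_j(p),s_j(p))$ with $|u_j|\le\delta e^{-j}$ and $|s_j|\le\delta e^j$, and
\[
\phi_sy=h_{u_j}\phi_{s_j}\phi_sx\qquad(0\le s\le Le^j).
\]
Apply Proposition~\ref{prop:close} and the ergodic theorem for $a_1$ on $\M^1$.
For $\nu$ almost every $p$, the regular levels have a density, and it exceeds $0.98$.

Let $E=\bigcap_{n\ge N}\E_n(\eta)$.
Let $E'$ be the set of pairs $p$ with the following two properties.
First, the orbit of $p$ spends a proportion at most $\epsilon/(4\eta L)$ of each interval $[0,S]$ outside $E$.
Second, the regular levels of $p$ fill more than two thirds of $(n,(1+\beta/2)n]$ for each $n\ge N$.
By Proposition~\ref{prop:close} and the maximal ergodic theorem, $\nu(E')>1-\epsilon/4$ when $N$ is large.

Let $p\in E'$ and let $j\ge N$ be regular for $p$.
We check \eqref{eqn:good} for $s_j=s_j(p)$.
Almost every $z$ has the form $h_r\phi_sx$ with $|r|\le\eta e^{-j}$ and $0\le s\le Le^j$.
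The times with $(\phi_sx,\phi_sy)\notin E$ account for area at most $\epsilon/2$.
Outside a further set of area $\epsilon/10$ we have $\phi_{s_j}z=h_{r-u_j}\phi_sy$.
For the remaining $z$ and all $i\le j$,
\[
d_i(z,\phi_{s_j}z)\le d_i(\phi_sx,\phi_sy)+3\eta.
\]
Since $4\eta\le\delta_0/3$, this gives \eqref{eqn:good}.

Now let $p,p'\in E'$, and let $N\le j<j'\le(1+\beta/2)j$ be regular for both.
We claim that, if $N$ is large,
\begin{equation}
\label{eqn:descent}
s_{j'}(p)=s_{j'}(p')\quad\textrm{implies}\quad s_j(p)=s_j(p').
\end{equation}
The segments from $x$ to $y$ at the two levels form a closed curve with holonomy $(u_j-u_{j'},s_j-s_{j'})$ and $d_j$-length $O(e^{\beta j/2})$.
Subtract the corresponding curve for $p'$.
We find that $(u,s_j(p)-s_j(p'))$ is the holonomy of a closed curve of $d_j$-length at most $\frac14e^{\beta j}$, for some $|u|\le4\delta e^{-j}$.
Choose $z$ in the sets \eqref{eqn:good} for both $p$ and $p'$, with $\phi_{s_j(p')}z\notin B_j$.
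Corollary~\ref{cor:unique} gives $\phi_{s_j(p')}z=h_u\phi_{s_j(p)}z$.
This is a closed curve of $d_j$-length at most $6\delta$, so it is contractible and has zero holonomy.
That proves \eqref{eqn:descent}.

Suppose that $p'$ lies on the forward orbit of $p$.
Then $s_j(p)=s_j(p')$ at every large level that is regular for both.
Such levels occur in every interval $(n,(1+\beta/2)n]$ with $n\ge N$.
By \eqref{eqn:descent} the equality holds at all common regular levels $j\ge N$.
Since $\nu$ is ergodic, $s_j(p)$ is almost surely constant on the set of $p\in E'$ for which $j$ is regular.
By Proposition~\ref{prop:close} this set has measure more than $1-\epsilon$ for all $j$ with $a_jY\in\G'$, apart from a set of density zero.
Let $\mathcal T$ consist of these $j\ge N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\nu\ne\mu\times\mu$ be an ergodic self-joining.
Letting $\epsilon\to0$ and $j\to\infty$ in \eqref{eqn:graph} gives times $\tau_k$ with $d_0(y,\phi_{\tau_k}x)\to0$ in $\nu$ measure.
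So $\nu$ is carried by the graph of a map $S=\lim\phi_{\tau_k}$, which is invertible by symmetry.
Thus the flow is simple.
The graph of any element of the centralizer is an ergodic self-joining, so the centralizer is the weak closure of the flow.

Every non-trivial factor of a simple flow is the quotient by a compact subgroup $H$ of the centralizer~\cite{V82,dJR}.
We show that $H$ is trivial.
Apply Proposition~\ref{prop:shifts} with $\epsilon=0.01$ to the graph of each $S\in H$.
By Fatou's lemma there are infinitely many thick $j$ at which the set $H_j$ of those $S$ satisfying \eqref{eqn:graph}, for some $|s_j|\le\eta e^j$, has Haar measure more than $\frac12$.
Fix such a $j$; then $H=H_jH_j$.

So for each $S\in H$ there is a number $s(S)$ with the following property.
For $x$ in a set of area more than $0.98$, a path of $d_j$-length at most $4\eta$ and vertical holonomy $s(S)$ joins $x$ to $Sx$.
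Loops of $d_j$-length at most $12\eta$ have zero holonomy, so $s$ is well defined and additive.
It is also bounded, so $s=0$.
Hence $d_0(x,Sx)\le2\eta e^{-j}$ on a set of area more than $0.98$.
Letting $j\to\infty$ shows that $S$ fixes a set of positive area.
By ergodicity $S$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:veech}]
Let $X$ be primitive and let $\M$ be its orbit.
Let $Y\in\M$ be typical and let $\nu\ne\mu\times\mu$ be an ergodic self-joining.
Apply Proposition~\ref{prop:shifts} with $\epsilon<c/3$, where $c$ comes from Proposition~\ref{prop:commutator}.

We claim that the $s_j$, $j\in\mathcal T$, are bounded.
Suppose that $t=s_j$ has large modulus.
Choose a thick level $n$ with $(1-\beta/2)\log|t|\le n\le\log|t|$, so that $N\le n\le j$.
Proposition~\ref{prop:commutator}, applied to $a_nY$, gives $|u|\le\eta e^{-n}$ with $\Delta_Y(u,t)\ge c$.
Let $z$ and $h_uz$ both lie in the set \eqref{eqn:good}, and let $\phi_tz\notin B_n$.
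The path from $\phi_tz$ through $z$ and $h_uz$ to $h_{-u}\phi_th_uz$ has zero holonomy.
Its $d_n$-length is at most $2|t|e^{-n}+2\le\frac14e^{\beta n}$.
By Corollary~\ref{cor:unique} it is closed, so $h_u\phi_tz=\phi_th_uz$.
Therefore $c\le2\epsilon+e^{-\beta n}$, which is false for large $|t|$.

Letting $j\to\infty$ in \eqref{eqn:graph} now shows that $\nu$ gives positive measure to the pairs $(x,\phi_tx)$ with $t$ bounded.
The number $t$ is an invariant function of the pair, so by ergodicity $\nu$ is carried by the graph of a single $\phi_t$.
Thus almost every $Y\in\M$ has minimal self-joinings.
Every element of $\SL$ is $U_ra_t$ times a rotation, and $U_ra_t$ only rescales the vertical flow.
So the flow on $X$ has minimal self-joinings in almost every direction.

Finally, let $X$ be any non-arithmetic Veech surface.
An ergodic self-joining projects to an ergodic self-joining of the primitive quotient.
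If the projection is the product measure, then the joining is absolutely continuous with respect to $\mu\times\mu$, because the cover is finite.
In almost every direction $\mu\times\mu$ is ergodic~\cite{AD}, so the joining equals $\mu\times\mu$.
\end{proof}

\end{document}
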